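\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\pd}{\partial}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Internal Modes and Threshold Resonances\\ of One Dimensional NLS Solitary Waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract}. We study the linearization of the one dimensional focusing NLS with power $p$ at its solitary wave. For $1<p<3$ we give a formula for the square of every internal frequency, with an error between $0$ and $\frac35(\frac{p-1}2)^4$. Both constants are optimal. This sharpens the interlacing theorem of Chang, Gustafson, Nakanishi and Tsai, and proves their conjecture. We also show that the edges of the continuous spectrum are resonant exactly at $p=3$ and along a sequence $p_j^*\downarrow1$, which we locate within $(j-1)^{-5}$. One internal mode is born at each $p_j^*$, and the eigenvalue curves are strictly monotone on either side of $p=3$.

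\section{Introduction}\label{sec1}

For each $p>1$, the nonlinear Schr\"odinger equation (NLS) on the line,
\[
 i\pd_t\Psi=-\pd_x^2\Psi-|\Psi|^{p-1}\Psi,
\]
has the solitary wave $Q(x)e^{it}$, where
\[
 Q(x)=\Big(\frac{p+1}2\Big)^{\frac1{p-1}}\sech^\be(x/\be),\qquad \be:=\frac2{p-1}.
\]
Small perturbations of this wave are governed by the {\it linearized operator}
\[
 \cL=\begin{bmatrix}0&L_-\\-L_+&0\end{bmatrix},\qquad
 L_+=-\pd_x^2+1-pQ^{p-1},\qquad L_-=-\pd_x^2+1-Q^{p-1},
\]
whose continuous spectrum is $\{ir: r\in\R,\ |r|\ge1\}$. Two features of the spectrum are central to asymptotic stability. The first is the set of {\it internal modes}, the eigenvalues $i\ka$ with $0<\ka<1$. The second is the presence of a {\it threshold resonance}, a bounded solution of $\cL\Phi=\pm i\Phi$ which is not in $L^2$.

The basic reference is the paper \cite{CGNT} of Chang, Gustafson, Nakanishi and Tsai. Put $S=\pd_x-Q'/Q$, and let $\mu_1\le\mu_2\le\dots\le1$ be the minimax values of the self-adjoint operator $H=SL_+S^*$. They showed that the nonzero eigenvalues of $\cL$ outside the continuous spectrum are the numbers $\pm\sqrt{-\mu_j}$ with $0\ne\mu_j<1$. One has $\mu_1=0<\mu_2$ for $p<5$, $\mu_1<0=\mu_2$ for $p>5$, and $\mu_3=1$ for $p>2$. Set
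\[
 \la_j:=1-\Big(1-\frac{j-1}\be\Big)^2,\qquad p_j:=\frac{j+1}{j-1},
\]
so that $\la_j$ is an eigenvalue of $L_\pm$ when $p<p_j$. Their interlacing theorem \cite[Theorem 3.8]{CGNT} says that, for $j\ge2$,
\begin{equation}\label{interlace}
 \mu_j>\la_j^2\quad(p<p_j),\qquad \mu_j<\la_{j+1}^2\quad(p<p_{j+1}).
\end{equation}
They also proved
\begin{equation}\label{conj}
 \mu_j\ge\la_j\la_{j+1}\quad(1<p<p_{j+1}),\qquad \mu_j\ge\la_j\quad(p_{j+1}\le p<p_j)
\end{equation}
for $j=2,3$, and conjectured \eqref{conj} for all $j$ \cite[Remark 3.9]{CGNT}. For $p<2$ their bounds leave two possible values for the number of internal modes. They found a resonance at $p=3$, but did not decide for which other $p$ there is one.

The results of the present paper are as follows.

\begin{enumerate}
\item {\bf Position of the eigenvalues.} If $1<p<3$, $j\ge2$ and $\mu_j<1$, then
\[
 \mu_j=\la_j\la_{j+1}+\Big(\frac{j(j-1)}2-\theta_j\Big)\Big(\frac{p-1}2\Big)^4,\qquad 0<\theta_j<\frac35,
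\]
and neither constant can be improved (Theorem \ref{th:loc}). For comparison, the interval in \eqref{interlace} has length of order $(p-1)^2$ for fixed $j$, and of order $p-1$ in the middle of the spectral gap. The conjecture \eqref{conj} follows for all $j$ (Corollary \ref{cor:conj}).

\item {\bf Number of eigenvalues.} For each $j\ge3$ there is an exponent $p_j^*$ such that $\mu_j<1$ if and only if $p<p_j^*$, and
\[
 0<p_j^*-\tfrac12(p_j+p_{j+1})<(j-1)^{-5}
\]
(Theorem \ref{th:thr}).

\item {\bf Resonances.} The thresholds $\pm i$ are resonances if and only if $p\in\{3,p_3^*,p_4^*,\dots\}$ (Theorem \ref{th:thr}). In particular, $p=3$ is the only resonant exponent in $[2,\infty)$.

\item {\bf Monotonicity.} Each internal frequency has positive derivative in $p$ for $p<3$, and negative derivative for $3<p<5$ (Theorem \ref{th:mon}).
\end{enumerate}

We do not obtain a closed formula for $p_j^*$, and the method does not extend to higher dimensions, where $Q$ is not explicit.

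Several parts of the picture have been settled by other authors. Eigenvalues $ir$ with $|r|>1$ do not exist; see Perelman \cite{Pe}, Krieger--Schlag \cite{KS}, Collot--Germain--Pacherie \cite{CGP} and, in all dimensions, Kim \cite{Kim}. Resonances are excluded for $p>5$ in \cite{KS}. Coles and Gustafson \cite{CG} described how the resonance at $p=3$ turns into an eigenvalue for nearby $p$. Cuccagna and Maeda \cite{CM1} showed that the resonant exponents form a discrete subset of $(1,\infty)$. Their asymptotic stability theorems for $p\in(3,5)$ in \cite{CM1}, and for $p$ near $2$ in \cite{CM2}, require $p$ to be nonresonant. They also assume some numerical observations of \cite{CGNT}: that the internal frequency has negative derivative on $(3,5)$, and that there is only one internal mode down to an exponent near $1.82$. Items 2--4 prove these facts, the exponent being $p_3^*$, slightly above $11/6$.

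In Section \ref{sec2} we use identities from \cite{CGNT} to pass to a weighted problem, whose spectrum remains discrete at the threshold. In Section \ref{sec3} we expand in Gegenbauer polynomials and obtain a three-term recurrence, whose matrix is positive definite above one index and negative definite below it. This gives a scalar equation for each eigenvalue. Sections \ref{sec4}--\ref{sec6} contain the three theorems. All decimals below are exact numbers, and no computer calculation is used.

{\it Notation}: $\nu=\be-1$, $y=x/\be$, $s=\sech y$ and, from now on, $t=\tanh y$. The inner product of $L^2(\R,dy)$ is $(\cdot,\cdot)$, and that of $\cH:=L^2(\R,s^2dy)=L^2((-1,1),dt)$ is $\ip{\cdot,\cdot}$. Quadratic forms are taken on real functions.

\section{A weighted formulation of the eigenvalue problem}\label{sec2}

\subsection{The operators $L_2$ and $L_3$}

Define $L_2$ and $L_3$ by
\[
 A_2:=\be^2L_2=-\pd_y^2+\be^2-\nu(\nu+1)s^2,\qquad
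 A_3:=\be^2L_3=-\pd_y^2+\be^2-\nu(\nu-1)s^2 .
\]
It is shown in \cite[Sections 3.2--3.5]{CGNT} that $L_2$ has a positive lower bound, that $SQ=HQ=0$, and that
\begin{equation}\label{mirror}
 L_-=S^*S,\qquad L_2=SS^*,\qquad H=SL_+S^*=S^*L_3S .
\end{equation}
Hence $F\mapsto v=SF$ is a bijection from $H^2\cap Q^\perp$ to $H^1$, with inverse $S^*L_2^{-1}$, and
\begin{equation}\label{quot}
 \frac{(F,HF)}{(F,F)}=\frac{(v,L_3v)}{(v,L_2^{-1}v)}=\be^{-4}\frac{(v,A_3v)}{(v,A_2^{-1}v)} .
\end{equation}
For $p<5$, the minimax values of this quotient are $\mu_2,\mu_3,\dots$.

\subsection{An operator with compact resolvent}

For $0<\ka\le1$ let
\[
 \om=\ka\be^2,\qquad a=\sqrt{\be^2-\om},\qquad b=\sqrt{\be^2+\om}.
\]
Writing $u=(f+g)/\sqrt2$ and $v=(f-g)/\sqrt2$, we consider the form
\begin{equation}\label{q}
\begin{split}
 q&=(u,A_2u)+(v,A_3v)-2\om(u,v)\\
  &=\int\big[f'^2+g'^2+a^2f^2+b^2g^2-\nu^2s^2(f^2+g^2)-2\nu s^2fg\big]\,dy .
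\end{split}
\end{equation}
Its Euler--Lagrange equations are
\begin{equation}\label{sys}
 -f''+a^2f=s^2(\nu^2f+\nu g),\qquad -g''+b^2g=s^2(\nu f+\nu^2g).
\end{equation}

Let $T_a=s^{-2}(-\pd_y^2+a^2)$ be the operator in $\cH$ with form $\int(f'^2+a^2f^2)\,dy$. The form domain is $H^1$ if $a>0$. If $a=0$ it is $\{f:f'\in L^2\}$, in which $H^1$ is dense. In the variable $t$, $T_a$ is the associated Legendre operator. It has the orthonormal eigenbasis
\[
 e_k=\text{const}\cdot s^a\,C_k^{(a+1/2)}(t),\qquad T_ae_k=\tau_ke_k,\qquad
 \tau_k=z_k^2-\tfrac14,\quad z_k:=a+k+\tfrac12\quad(k\ge0),
\]
where $C_k^{(a+1/2)}$ is the Gegenbauer polynomial. The function $e_k$ has the parity of $k$, and the classical recurrence \cite[Section 4.7]{Sz} reads
\begin{equation}\label{rec}
 te_k=\alpha_{k+1}e_{k+1}+\alpha_ke_{k-1},\qquad \alpha_0=0,\qquad
 \alpha_k^2=\frac{k(k+2a)}{4z_{k-1}z_k}\quad(k\ge1).
\end{equation}
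Thus $q$ is the form of the operator
\[
 M(\be,\ka)=\begin{bmatrix}T_a-\nu^2&-\nu\\-\nu&T_b-\nu^2\end{bmatrix}
\]
in $\cH\oplus\cH$, which has compact resolvent. Denote its eigenvalues by $\La_0\le\La_1\le\cdots$. The function $\La_n(\be,\ka)$ is continuous in $\ka\in(0,1)$, and $\La_n(\be,1)$ is continuous in $\be$, since in both cases the form varies continuously on a fixed domain.

\begin{lemma}\label{lem:equiv}
(a) Let $p<5$ and $n\ge0$. Then $\mu_{n+2}<\ka^2$ if and only if $\La_n(\be,\ka)<0$. In particular, if $\mu_{n+2}<1$ then $\La_n(\be,\sqrt{\mu_{n+2}})=0$.

(b) For every $p>1$, the kernel of $M(\be,1)$ consists of the bounded solutions of \eqref{sys} with $\ka=1$. It is isomorphic to the space of bounded solutions of $\cL\Phi=i\Phi$, and solutions in $L^2(dy)$ correspond to each other.
\end{lemma}

\begin{proof}
(a) Completing the square in $u$ shows that $q$ has the same negative index as the form $(v,A_3v)-\om^2(v,A_2^{-1}v)$ on $H^1$. Now apply \eqref{quot}, using the density of $H^1$ if $\ka=1$. The last claim follows by continuity in $\ka$.

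(b) For an element of the kernel, $g$ is bounded and $|f|\le C(1+|y|)^{1/2}$. By \eqref{sys}, $f''$ decays exponentially. So does $f'\in L^2$, and hence $f$ is bounded. Conversely, if $(f,g)$ is a bounded solution, then $f'$, $g$ and $g'$ decay exponentially, so $(f,g)$ lies in the kernel.

When $\ka=1$, \eqref{sys} is equivalent to $L_2L_3v=v$, $u=L_3v$. The equation $\cL\Phi=i\Phi$ is equivalent to $L_+L_-w=w$ for the second component $w$ of $\Phi$. From \eqref{mirror} we get $S^2L_+L_-=L_2L_3S^2$, the form of the identity used by Martel \cite{Ma}. So $w\mapsto v=S^2w$ maps one four dimensional solution space into the other. It is bijective, because \eqref{mirror} also gives $w=L_+S^*S^*L_3v$. Finally, if a solution of either equation lies in $L^\infty$ or in $L^2$, then so do all its derivatives.
\end{proof}

\begin{lemma}\label{lem:first}
Let $\be>1$ and $\Gamma:=b(b+1)-\nu^2$, so that $\Gamma>\nu$. Then $\La_n<0$ if $\tau_n<\nu^2$, and $\La_n>0$ if $\tau_n>\nu^2+\nu^2/\Gamma$.
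\end{lemma}

\begin{proof}
For the first claim, take $g=0$ and $f\in\mathrm{span}\{e_0,\dots,e_n\}$. For the second, if $f\perp e_0,\dots,e_{n-1}$ in $\cH$, then $q\ge(\tau_n-\nu^2)\ip{f,f}+\Gamma\ip{g,g}-2\nu\ip{f,g}$.
\end{proof}

\section{A three-term recurrence}\label{sec3}

Throughout this section we assume that $\be>1$, $0<\ka\le1$ and $\La_n(\be,\ka)=0$. Put
\[
 z:=z_n,\qquad \de:=z-\nu,\qquad h:=n+\tfrac32,\qquad\text{so that}\qquad \be=z+1-\de=a+h-\de .
\]
Lemma \ref{lem:first} gives
\begin{equation}\label{apriori}
 \tfrac14\le z^2-\nu^2=\de(2\nu+\de)\le\tfrac14+\nu^2/\Gamma,\qquad\text{hence}\qquad 0<\de<\tfrac12 .
\end{equation}
The quantities to be estimated are
\begin{equation}\label{WZ}
 W:=\frac{4\om\de}{1-4\de^2}-\be,\qquad Z:=(1-4\de^2)W .
\end{equation}

\subsection{Reduction to a scalar equation}

Let $\phi(r)=r/(r^2-\frac14)$, which is odd, and decreasing for $r>\frac12$. By \eqref{apriori}, the numbers
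\[
 P_k:=\frac1{z_k^2-(\nu+\frac12)^2}+\frac1{z_k^2-(\nu-\frac12)^2}=\frac{\phi(z_k-\nu)+\phi(z_k+\nu)}{z_k}
\]
are finite. Define bounded self-adjoint operators on $\cH$ by $Pe_k=P_ke_k$ and $J:=s^2+\om P$. We write $\psi_k=\ip{\psi,e_k}$ and $J_{k,l}=\ip{e_k,Je_l}$.

\begin{lemma}\label{lem:J}
The kernel of $M(\be,\ka)$ is spanned by one pair $(f,g)$, which has the parity of $n$. The function $\psi=s^{-2}g$ lies in $\cH$ and satisfies $J\psi=0$, $\psi_n\ne0$.
\end{lemma}

\begin{proof}
Let $(f,g)$ be in the kernel. Since $f,g$ are bounded and $b>1$, the second equation in \eqref{sys} gives $g=O(e^{-c|y|})$ for some $c>1$. So $\psi\in\cH$. Testing \eqref{sys} with $e_k$ and using $b^2=a^2+2\om$, we find
\[
 (\tau_k-\nu^2)f_k=\nu g_k,\qquad (\tau_k-\nu^2)g_k+2\om\psi_k=\nu f_k .
\]
Elimination of $f_k$ gives $g_k=-\om P_k\psi_k$, that is, $J\psi=0$.

For $k>n$ we have $P_k>0$. For $k<n$ both fractions in $P_k$ are negative, and $\om P_k<-1$ because $\om=\be^2-a^2>(\nu+\frac12)^2-z_k^2$. Since $0<s^2\le1$, the form of $J$ is positive definite on the modes $k>n$ and negative definite on the modes $k<n$. Let $\psi^+$ and $\psi^-$ be the corresponding parts of $\psi$. If $\psi_n=0$, then
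\[
 0=\ip{\psi^+-\psi^-,J\psi}=\ip{\psi^+,J\psi^+}-\ip{\psi^-,J\psi^-},
\]
so $\psi=0$, and then $g=f=0$. Thus $(f,g)\mapsto\psi_n$ is injective on the kernel. As $M$ preserves parity, the lemma follows.
\end{proof}

To write the entries of $J$, set
\[
 G_k:=z_k-\frac{a^2-\frac14}{z_k}\quad(k\ge0),\qquad G_{-1}:=-1,\qquad G_\pm:=G_{n\pm1}.
\]
Then $G_0=1$, and $G_{k+1}-G_{k-1}\ge\frac85$ for all $k\ge0$. By \eqref{rec}, $4z_k\alpha_k^2=G_{k-1}+1$ and $4z_k\alpha_{k+1}^2=G_{k+1}-1$. Since $s^2=1-t^2$, the only nonzero entries of $J$ are given by
\begin{equation}\label{entries}
\begin{split}
 &d_k:=z_kJ_{k,k}=z_k-\tfrac14(G_{k-1}+G_{k+1})+\om\phi(z_k-\nu)+\om\phi(z_k+\nu),\\
 &z_kz_{k+2}J_{k,k+2}^2=\tfrac1{16}(G_{k+1}^2-1).
\end{split}
\end{equation}

\begin{proposition}\label{prop:sec}
We have
\begin{equation}\label{secular}
 W=\de-1-\frac{G_++G_-}4+\om\phi(2z-\de)-\frac{G_+^2-1}{16D_+}+\frac{G_-^2-1}{16D_-},
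\end{equation}
where the last term is absent if $n\le1$, and $D_\pm$ are positive numbers with
\begin{equation}\label{D0}
 z_{n+2}\,\om P_{n+2}\le D_+\le d_{n+2},\qquad z_{n-2}(\om|P_{n-2}|-1)\le D_-\le-d_{n-2}.
\end{equation}
\end{proposition}

\begin{proof}
Normalize $\psi_n=1$ and let $X_\pm=\pm\ip{\psi^\pm,J\psi^\pm}\ge0$. The rows $k\ne n$ of $J\psi=0$ give
\[
 \ip{e_{n\pm2},J\psi^\pm}=-J_{n,n\pm2},\qquad X_\pm=\mp J_{n,n\pm2}\,\psi_{n\pm2}.
\]
The row $k=n$ then reads $d_n=zX_+-zX_-$. As $\om\phi(\de)=-\be-W$, this is \eqref{secular} with $D_\pm=z_{n\pm2}J_{n,n\pm2}^2/X_\pm$.

The Cauchy--Schwarz inequality for the two definite blocks gives $J_{n,n\pm2}^2\le|J_{n\pm2,n\pm2}|X_\pm$, which proves the upper bounds. The lower bounds follow from $X_+\ge\om P_{n+2}\psi_{n+2}^2$ and $X_-\ge(\om|P_{n-2}|-1)\psi_{n-2}^2$.
\end{proof}

\begin{lemma}\label{lem:D}
(a) For $n\ge0$, $\ \om\phi(2+\de)\le D_+\le\om\phi(2+\de)+z+\frac85$.

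(b) For $n\ge1$, $\ \de\le\frac18$.

(c) For $n\ge2$, $\ \om\phi(2-\de)-\om\phi(2z-2-\de)-(z-2)\le D_-\le\om\phi(2-\de)-z$.
\end{lemma}

\begin{proof}
The lower bounds in (a) and (c) are immediate from \eqref{D0}.

(a) We have $z_{n+2}+\nu=2\be+\de$, and $\phi(2\be+\de)\le1/(2\be)$ because $\de(2\be+\de)\ge\frac14$. The function $r-(a^2-\frac14)/r$ is nondecreasing for $r\ge\frac12$, and $z+1>\be$, so $G_+\ge\om/\be$. Hence $\om\phi(2\be+\de)\le\frac12G_+$. Insert this and $G_{n+3}\ge G_++\frac85$ in $d_{n+2}$.

(b) Note that $\om=(h-\de)(\be+a)\ge(n+1)\be$ and $b>\be$. For $n\ge2$ this gives $\Gamma\ge6\nu+5$. For $n=1$ the pair $(f,g)$ is odd, so the proof of Lemma \ref{lem:first} gives \eqref{apriori} with $\Gamma$ replaced by $(b+1)(b+2)-\nu^2\ge7\nu+8$. Suppose $\de>\frac18$, and let $r=z-\frac18>\nu$. Then $z^2-\nu^2>\frac r4+\frac1{64}$, and \eqref{apriori} implies
\[
 (16r-15)(7r+8)<64r^2\quad(n=1),\qquad (16r-15)(6r+5)<64r^2\quad(n\ge2).
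\]
The first fails for $r\ge\frac{11}8$ and the second for $r\ge\frac{19}8$. But $r\ge n+\frac38$.

(c) We have
\[
 \om=(z-1)G_-+\be^2-(z-1)^2-\tfrac14\ge(z-1)(G_-+4-2\de),\qquad \phi(2z-2-\de)\ge\frac1{2(z-1)} .
\]
Together with $G_{n-3}\le G_--\frac85$, this gives $-d_{n-2}\le\om\phi(2-\de)-z-\frac25+\de$. Now use (b).
\end{proof}

\subsection{Bounds for $W$}

The last two terms of \eqref{secular} nearly cancel. The next proposition makes this quantitative, uniformly in $n$ and $\be$.

\begin{proposition}\label{prop:W}
Let $n\ge1$ and $\xi:=1-a/z\in(0,1]$. Then $\ 0.04\le zW\le0.58+0.79\,\xi$.
\end{proposition}

\begin{proof}
We have $z\ge a+\frac32$ and $\de\le\frac18$. Put
\[
 \si=\frac{a^2-\frac14}{z^2-1},\qquad \eta=(1-\de)^2-\tfrac14+\si,\qquad \rho=\frac\om z,\qquad c=\rho-G_+ .
\]
Direct computation gives
\begin{equation}\label{ids}
 G_\pm=z(1-\si)\pm(1+\si),\qquad \rho=z(1-\si)+2-2\de+\frac\eta z,\qquad c=1-\si-2\de+\frac\eta z .
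\end{equation}
With $Y_\pm=z(G_\pm^2-1)/D_\pm$, equation \eqref{secular} becomes
\begin{equation}\label{sec2z}
 2zW=\eta+R-\tfrac18(Y_+-Y_-),\qquad R:=\om\,\frac{\de(2z-\de)+\frac14}{(2z-\de)^2-\frac14}.
\end{equation}
If $n=1$, then $G_-=1$ and $Y_-=0$. From $-\frac1{4(z^2-1)}\le\si\le\frac{z-2}{z+1}$ we obtain, with $\si_+=\max(\si,0)$,
\begin{equation}\label{ranges}
 -\tfrac15\le\si<1,\quad 0.3<\eta<\tfrac74,\quad \si+\frac\eta z\ge\si_+,\quad \rho\ge3.55,\quad -\tfrac14\le c\le1+\frac{0.85}z .
\end{equation}
We shall use the following fact: if $G+\gamma>0$, then
\begin{equation}\label{lin}
 \frac{G^2-1}{G+\gamma}\ge G-\gamma\quad(|\gamma|\ge1),\qquad \frac{G^2-1}{G+\gamma}\le G-\gamma\quad(|\gamma|\le1).
\end{equation}

{\it Lower bound.} Let $\ell_\pm=1/\phi(2\pm\de)=2\pm\de-\frac1{4(2\pm\de)}$. Then
\[
 1.741\le\ell_-\le\tfrac{15}8-\de,\qquad \ell_+\le2.01,\qquad \ell_+-\ell_-\le4\de .
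\]
By \eqref{ranges}, $c^2-1\le2.2/z$. Hence Lemma \ref{lem:D}(a) gives
\[
 Y_+\le\ell_+\frac{(\rho-c)^2-1}\rho\le\ell_+(\rho-2c)+\frac5{4z}.
\]
Next let $\gamma=\rho-\ell_--G_-=3-2\de-\ell_-+\si+\eta/z$, so that $\gamma\ge\frac98-\de\ge1$. By Lemma \ref{lem:D}(c) and \eqref{lin},
\[
 Y_-\ge\ell_-(G_--\gamma)=\ell_-\big(\rho-2c-4(1+\si)+\ell_-\big).
\]
For $n=1$ this holds trivially. Also $8R\ge4\rho\de+\frac\rho{2z}\ge4\rho\de+\frac{1-\si}2+\frac7{8z}$. Since $\rho\ge2c$, it follows from \eqref{sec2z} that
\[
 16zW\ge(8-4\ell_-)(1+\si)+\frac{1-\si}2+8\de c+\ell_-^2-2-16\de+8\de^2-\frac3{8z}.
\]
Using $8-4\ell_-\ge\frac12+4\de$ and $8\de c\ge4\de(1-\si)-16\de^2$, we conclude that
\[
 16zW\ge\ell_-^2-\tfrac54-8\de-8\de^2\ge0.65 .
\]

{\it Upper bound.} Let $\ell=1/\phi(2)=\frac{15}8$. Lemma \ref{lem:D}(a) gives $\ell D_+/z\le G_++c+\ell+3/z$, so by \eqref{lin},
\[
 Y_+\ge\ell\,(G_+-c-\ell-3/z).
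\]
The function $r\phi(2r-\frac18)$ decreases for $r\ge\frac32$, and therefore
\begin{equation}\label{054}
 \phi(2r-\de)\le0.54/r\qquad(r\ge\tfrac32).
\end{equation}
Let $n\ge2$, so that $z\ge\frac52$ and $0.54(z+1)^2\le(z-1)(z+2)$. As $\om\le(z+1)^2-\si_+(z^2-1)$, we get from \eqref{054} that $\om\phi(2z-2-\de)\le z+2-0.54\,\si_+z$. Then Lemma \ref{lem:D}(c), \eqref{ids} and \eqref{ranges} give
\[
 \ell D_-/z\ge\rho-\tfrac{15}4+\si_+\ge G_--1+2\si_+ .
\]
By \eqref{lin}, $Y_-\le\ell(G_-+1-2\si)$, which is again trivial for $n=1$. Thus
\[
 Y_--Y_+\le\ell\Big(\ell-5\si+\frac{19}{4z}\Big).
\]
To bound $R$ we use \eqref{054}, $(2z-\de)^2-\frac14\ge\frac72z^2$, and $4\om\de\le\be+W\le z+1+W$:
\[
 R\le0.54\,\rho\de+\frac\rho{14z}\le0.135\Big(1+\frac{1+W}z\Big)+\frac{1-\si}{14}+\frac{0.227}z .
\]
Inserting these bounds and $\eta\le\frac34+\si$ in \eqref{sec2z}, we obtain
\[
 2zW\le1.16+\frac{1-\si}4+\frac{1.48+0.135\,W}z .
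\]
In particular $W<1$. Now $z-a\ge\frac32$ gives $1/z\le\frac23\xi$. It also gives $1-\si\le2\xi$, which is equivalent to $z(z-a)^2+2a\ge\frac54z$. Hence $2zW\le1.16+1.58\,\xi$.
\end{proof}

\section{Sharp estimates of the eigenvalues}\label{sec4}

\begin{theorem}[Position of eigenvalues]\label{th:loc}
Let $1<p<3$ and $j\ge2$, and suppose that $\mu_j<1$. Then
\[
 \mu_j=\la_j\la_{j+1}+\Big(\frac{j(j-1)}2-\theta_j(p)\Big)\Big(\frac{p-1}2\Big)^4\qquad\text{with}\qquad 0<\theta_j(p)<\frac35 .
\]
Moreover, $\theta_2(p)\to0$ as $p\to3-$, and $\theta_2(p)\to\frac35$ as $p\to1+$.
\end{theorem}

\begin{proof}
By Lemma \ref{lem:equiv}, Section \ref{sec3} applies with $n=j-2$, $h=j-\frac12$ and $\om^2=\be^4\mu_j$. Put $m=\be-h=a-\de$. Since $\be^2\la_j=\be^2-(m+\frac12)^2$ and $\be^2\la_{j+1}=\be^2-(m-\frac12)^2$, we have
\[
 \be^4\la_j\la_{j+1}+\tfrac12j(j-1)=(\be^2-m^2)^2-m\be-\tfrac1{16}.
\]
Substituting $\om=\be^2-(m+\de)^2$ and using \eqref{WZ}, we find
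\begin{equation}\label{Theta}
 \Theta:=\theta_j+\tfrac1{16}=(\be^2-m^2)^2-m\be-\om^2=mZ+2\de^2h^2-\de^4 .
\end{equation}
We must show that $0.0625<\Theta<0.6625$. We also note that $\om=(h-\de)(\be+a)$ gives
\begin{equation}\label{dh}
 4\de h=\frac{\be+Z+4a\de^2}{\be+a}.
\end{equation}

{\it Case 1: $j\ge3$.} Here $\de\le\frac18$ and $\be\ge\frac{19}8$. Proposition \ref{prop:W} gives
\[
 \frac1{27\be}\le Z\le W\le\frac{1.37}z\le0.92\,\xi .
\]
Since $\be+a\le2z$, it follows from \eqref{dh} that
\begin{equation}\label{dh2}
 \frac\be{\be+a}\le4\de h\le1-\frac{15}{32}(1-\xi)+\frac W\be\le0.54+0.86\,\xi .
\end{equation}
As $mZ\le aW=(1-\xi)zW$, we get
\[
 \Theta\le(1-\xi)(0.58+0.79\,\xi)+\tfrac18(0.54+0.86\,\xi)^2\le0.617+0.327\,\xi-0.697\,\xi^2<0.66 .
\]

For the lower bound, suppose first that $m\ge0$. By \eqref{dh2} and the inequality of arithmetic and geometric means,
\[
 \Theta\ge\frac{1+a/\be}{27}+\frac1{8(1+a/\be)^2}-\frac{1+\de/\be}{27}-\de^4
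 \ge\frac3{(8\cdot54^2)^{1/3}}-\frac{20}{19\cdot27}-8^{-4}>0.065 .
\]
Suppose next that $m<0$, so that $a=\de-|m|$. The first expression in \eqref{Theta} is then
\[
 \Theta=2(\be\de)^2+\be|m|(1-4\be\de)+m^4-a^4\ge\min\big\{2(\be\de)^2,\ \be\de-2(\be\de)^2\big\}-8^{-4},
\]
because $0<\be|m|\le\be\de$. Both $h$ and $\be+a$ lie in $[\be,\frac{20}{19}\be]$, so \eqref{dh2} gives $0.22\le\be\de\le0.35$. Hence $\Theta>0.09$.

{\it Case 2: $j=2$, the bound $\theta_2>0$.} Here $\be^4\mu_2=4\nu(2\nu+1)+1-\theta_2$. By \eqref{quot} and the Cauchy--Schwarz inequality,
\begin{equation}\label{test}
 \be^4\mu_2\le\frac{(u,A_2u)(v,A_3v)}{(u,v)^2}
\end{equation}
whenever $(u,v)\ne0$. For $k>0$ and real $l$,
\begin{equation}\label{sk}
 \frac{\big(s^k,(-\pd_y^2+\be^2-l(l+1)s^2)s^k\big)}{(s^k,s^k)}=\be^2-l^2+\frac{(k-l)^2}{2k+1}.
\end{equation}
With $u=v=s^\nu$, the right side of \eqref{test} equals $4\nu(2\nu+1)+1$. The function $s^\nu$ is an eigenfunction of $A_2$ but not of $A_3$, so it does not minimize \eqref{quot}. Thus $\theta_2>0$.

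{\it Case 3: $j=2$, the bound $\theta_2<\frac35$.} For $\be\le\frac32$, the known case $\mu_2\ge\la_2$ of \eqref{conj} gives
\begin{equation}\label{small}
 \theta_2\le3\nu^2-2\nu^3\le\tfrac12 .
\end{equation}
Let $\be>\frac32$, that is, $m>0$. Put $r=\frac32-\de$, $\de_0=\frac32-\sqrt2$ and $\Delta=\de-\de_0=\sqrt2-r$. We have $\om=r(2\be-r)$, while Case 2 gives $\om^2<8\be^2-12\be+5<2(2\be-\sqrt2)^2$. Hence $\Delta>0$.

For $n=0$ we have $z=m+\de+\frac12$, $\om=r(2z+\frac12-\de)$, $G_-=-1$ and $G_+=1+\frac{2z}{z+1}$. So \eqref{secular} reads
\begin{equation}\label{W0}
 W=\frac1{2(z+1)}+\frac r{4m+1+2\de}-\frac{z(z+\frac12)}{2(z+1)^2D_+}.
\end{equation}
In particular $Z\le\frac13+r(1-2\de)$. By \eqref{WZ},
\[
 4\be(2-r^2)=Z+4\de r^2\le\tfrac13+r+4\de(1-\de)r\le\tfrac13+2r\le\tfrac43(\sqrt2+r).
\]
Thus $\Delta\le\frac1{3\be}\le\frac29$, and $1-4\de^2\ge0.6$.

Let $\gamma=\sqrt2\,\phi(2+\de_0)$ and $\chi=(1+2\gamma)^{-1}=\frac7{10}(2-\sqrt2)$. By Lemma \ref{lem:D}(a),
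\[
 D_+\le\gamma(2z+\tfrac12)+z+\tfrac85\le(z+1)/\chi .
\]
Put $\zeta=m/(z+1)$, so that $1-\zeta=\frac{3/2+\de}{\be+\de}\ge\frac3{2\be}\ge\frac92\Delta$. Since $z(z+\frac12)\ge m(z+1)$, \eqref{W0} gives
\[
 mW\le\frac{\zeta-\chi\zeta^2}2+\frac r4
 =B-\frac\Delta4-\frac{1-2\chi}2(1-\zeta)-\frac\chi2(1-\zeta)^2\le B-0.65\,\Delta-4\Delta^2,
\]
where $B=\frac12(1-\chi)+\frac14\sqrt2=\frac15(3\sqrt2-1)$. We insert this in \eqref{Theta}, and use $\frac92-4B<2$ and $\de^2-\de_0^2\le0.172\,\Delta+\Delta^2$:
\begin{align*}
 \Theta&\le B+(\tfrac92-4B)\de^2-\de_0^4-0.39\,\Delta-2.4\,\Delta^2\\
 &<B(1-4\de_0^2)+\tfrac92\de_0^2-\de_0^4=\big(\tfrac{88}5-12\sqrt2\big)+\big(12\sqrt2-\tfrac{271}{16}\big)=0.6625 .
\end{align*}

{\it The limits.} The limit as $p\to3-$ follows from \eqref{small}. For $p\to1+$, take $u=s^{\nu-1/5}$ and $v=s^{\nu-3/5}$ in \eqref{test}. Since $\int s^{2k}dy$ is the Beta integral with parameters $k$ and $\frac12$, Stirling's formula gives
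\[
 \frac{(u,u)(v,v)}{(u,v)^2}=1+\frac1{50\nu^2}+O(\nu^{-3}).
\]
Then \eqref{sk} yields $1-\theta_2\le\frac2{25}+\frac4{25}+\frac4{25}+O(\nu^{-1})$. Together with Case 3, this shows that $\theta_2\to\frac35$.
\end{proof}

\begin{corollary}\label{cor:conj}
The conjectured bounds \eqref{conj} hold for every $j\ge2$.
\end{corollary}

\begin{proof}
We may assume that $j\ge3$ and $\mu_j<1$. The first bound is contained in Theorem \ref{th:loc}. In the range of the second, $m\le\frac12$, so Lemma \ref{lem:D}(b) gives $a\le m+\frac18<(m+\frac12)/\sqrt2$. Hence
\[
 \mu_j=(1-a^2/\be^2)^2\ge1-2a^2/\be^2>1-(m+\tfrac12)^2/\be^2=\la_j .\qedhere
\]
\end{proof}

\section{Number of eigenvalues and threshold resonances}\label{sec5}

\begin{theorem}[Thresholds]\label{th:thr}
There are exponents $p_j^*\in(p_{j+1},p_j)$, $j\ge3$, satisfying
\begin{equation}\label{pstar}
 0<p_j^*-\frac{p_j+p_{j+1}}2<\frac1{(j-1)^5},
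\end{equation}
with the following properties.

(a) For $j\ge3$, $\mu_j<1$ if and only if $p<p_j^*$. For $p\in(1,5)\setminus\{3\}$, the number of internal modes is exactly $1+\#\{j\ge3:p<p_j^*\}$. For the other $p>1$ there are none.

(b) Let $p>1$. The equation $\cL\Phi=\pm i\Phi$ has a nonzero bounded solution if and only if $p\in\{3,p_3^*,p_4^*,\dots\}$. This solution is unique up to a factor, and is not in $L^2$.
\end{theorem}

\begin{proof}
Let $\ka=1$, so that $a=0$, $\tau_k=k(k+1)$, and
\begin{equation}\label{q1}
 \be^{-2}q=\int\Big[\frac{u'^2+v'^2}{\be^2}+(u-v)^2-\Big(1-\frac1\be\Big)s^2u^2-\Big(1-\frac1\be\Big)\Big(1-\frac2\be\Big)s^2v^2\Big]dy .
\end{equation}
We determine the sign of each $\La_n(\be,1)$. The test pair $(f,g)=(1,0)$ shows that $\La_0<0$ for $\be\ne1$. For $\be=1$ we have $M=T_0\oplus T_{\sqrt2}$, so $\La_0=0<\La_1$.

Let $n\ge1$. If $\be<1$, dropping $(u-v)^2$ bounds $q$ from below by the form of
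\[
 \big(T_0+\be(1-\be)\big)\oplus\big(T_0-(1-\be)(2-\be)\big).
\]
This operator has only one nonpositive eigenvalue, because $(1-\be)(2-\be)<2=\tau_1$. So $\La_n>0$. By Lemma \ref{lem:first}, $\La_n>0$ also for $1<\be\le n+1$, and $\La_n<0$ for large $\be$. On $[2,\infty)$, \eqref{q1} shows that $\be^{-2}\La_n$ is strictly decreasing. Therefore $\La_n(\cdot,1)$ has exactly one zero in $(0,\infty)$, and it is negative precisely to the right of that zero. Let $p_{n+2}^*$ be the corresponding exponent.

Lemmas \ref{lem:equiv} and \ref{lem:J} now give (a) and (b), except for the claim about $L^2$. Here the $\mu_j\in(0,1)$ are distinct by \eqref{apriori}, part (a) for $p\ge5$ is known from \cite{CGNT}, and $-i$ is treated by complex conjugation.

At the zero, with $j=n+2$, we have $\be=h-\de\in(j-1,j)$, so $p_j^*\in(p_{j+1},p_j)$. The midpoint of this interval corresponds to $\bar\be=h-\frac1{4h}=j(j-1)/h$. By \eqref{dh}, $\bar\be-\be=Z/(4h\be)$, and so
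\[
 p_j^*-\frac{p_j+p_{j+1}}2=\frac2\be-\frac2{\bar\be}=\frac Z{2j(j-1)\be^2}.
\]
Proposition \ref{prop:W} gives $0<Z<2/(j-\frac32)$. Since $j(j-\frac32)\ge(j-1)^2$, this proves \eqref{pstar}.

For completeness we exclude $L^2$ solutions, by an argument of the kind used for embedded eigenvalues in \cite{Pe,KS}. Only $\nu\ge0$ is relevant. Suppose that $F=(f,g)\ne0$ is in $L^2(dy)$ and solves \eqref{sys}, that is,
\[
 -\pd_t\big((1-t^2)\pd_tF\big)+\frac1{1-t^2}\begin{bmatrix}0&0\\0&b^2\end{bmatrix}F=\begin{bmatrix}\nu^2&\nu\\\nu&\nu^2\end{bmatrix}F .
\]
The only singular points are $\pm1$ and $\infty$, and they are regular. The exponents at $\pm1$ are $0,0,\pm b/2$. At each end, the solutions which are square integrable in $y$ are the multiples of the Frobenius solution with the largest exponent $b/2$. Hence $(1-t^2)^{-b/2}F$ is holomorphic at $\pm1$, and so it is entire. It has polynomial growth, so it is a polynomial, of degree $d$ say. The leading terms at infinity show that $(b+d)(b+d+1)$ equals one of the eigenvalues $\nu(\nu\pm1)$ of the matrix on the right. This is impossible, since $b>\nu\ge0$.
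\end{proof}

\section{Dependence of the eigenvalues on $p$}\label{sec6}

\begin{theorem}[Monotonicity]\label{th:mon}
We have $d\mu_2/dp>0$ on $(1,3)$ and $d\mu_2/dp<0$ on $(3,5)$. For $j\ge3$, $d\mu_j/dp>0$ on $(1,p_j^*)$. On $(5,\infty)$, $\mu_1$ is strictly decreasing.
\end{theorem}

\begin{proof}
On the stated subintervals of $(1,5)$, $\mu_j=\ka^2$ is a simple isolated eigenvalue of $H$. In the variable $y$, $H$ is an analytic family in $\be$ with fixed domain. So $\ka$ and a corresponding solution $(f,g)\in H^1\times H^1$ of \eqref{sys} depend smoothly on $\be$. This solution is a critical point of $q$ with $q=0$. Differentiating the last equation gives
\[
 2\be^2(u,v)\,\frac{d\ka}{d\be}=\pd_\be q,
\]
where $\pd_\be$ is taken with $\ka,f,g$ fixed. Here $\om(u,v)=(u,A_2u)>0$. Put
\[
 K=\int(f'^2+g'^2)\,dy,\qquad U=\ip{f,f}+\ip{g,g},\qquad X=\ip{f,g}.
\]
Since $b>\be>|\nu|$, testing the second equation in \eqref{sys} with $g$ shows that $\nu X\ge0$. By \eqref{q} and $q=0$,
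\[
 \frac\be2\,\pd_\be q=\int(a^2f^2+b^2g^2)\,dy-\be\nu U-\be X=-K-\nu(U-X)-X .
\]
If $\nu<0$, the middle expression is positive. If $\nu>0$, the last one is negative, as $0\le X\le U/2$. Since $d\be/dp<0$, the claims for $p<5$ follow.

For $p>5$, \eqref{quot} gives $\be^2\mu_1=\min_v(v,A_3v)/(v,L_2^{-1}v)<0$, where
\[
 A_3=-\pd_y^2+\be^2-(1-\be)(2-\be)s^2,\qquad L_2=-\be^{-2}\pd_y^2+1+(\be^{-1}-1)s^2 .
\]
As $\be$ decreases, both $A_3$ and $L_2^{-1}$ decrease. Hence the negative number $\be^2\mu_1$ decreases, and so $\mu_1$ decreases strictly.
\end{proof}

\end{document}
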